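\documentclass[reqno,11pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title[Low-temperature phases on transitive graphs]{On the coexistence of low-temperature phases on transitive graphs via disagreement percolation}
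\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At large fugacity, the hard-core model on $\mathbb Z^d$ has an even and an odd phase. The symmetry exchanging them moves the lattice, and on other transitive graphs it can no longer be applied to a finite region. We determine when the two phases nevertheless coexist. On an infinite bipartite transitive graph, the hard-core model has several Gibbs measures at some fugacity if and only if the graph has superlinear growth, that is, if and only if its edge-percolation has a supercritical phase. In that case coexistence holds at every fugacity above a constant depending only on the degree.

This is a special case of a Pirogov--Sinai theorem valid on every quasi-transitive graph of superlinear growth. For models with finitely many ground states and a local Peierls condition, we construct the stable phases, and on amenable graphs we show that they account for all periodic Gibbs measures. Earlier forms of the theory need interfaces to be connected, which fails already on the lamplighter group. We replace contours and the cluster expansion by disagreement percolation through the finite pieces cut off from the dominant phase, adapting an idea that Blanca and Gheissari introduced for low-temperature random-cluster dynamics.
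\end{abstract}

\maketitle

\section{Introduction}

The hard-core model is the basic lattice model of a gas whose particles cannot overlap. On a finite graph $G=(V,E)$, a configuration $\sigma\in\{0,1\}^V$ records which vertices are occupied, and at fugacity $\lambda>0$ it has probability
\begin{equation}\label{eq:hard-core}
\mu_{G,\lambda}(\sigma)\ \propto\ \prod_{v\in V}\lambda^{\sigma(v)}\prod_{\{u,v\}\in E}\big(1-\sigma(u)\sigma(v)\big)\,.
\end{equation}
On an infinite graph, a Gibbs measure is a law on independent sets whose conditional distributions on finite regions have this form. On $\mathbb Z^d$ with $d\ge2$, Dobrushin~\cite{Dob68} showed that for large $\lambda$ there are at least two Gibbs measures, one favoring the even vertices and one favoring the odd vertices.

Which features of a graph make such coexistence possible? For the Ising and Widom--Rowlinson models the answer is known. H\"aggstr\"om~\cite{Hag00} showed that on a bounded-degree graph they have a phase transition exactly when the critical parameter $p_c$ of edge-percolation is less than $1$. Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY20} proved that a quasi-transitive graph has $p_c<1$ exactly when it has superlinear growth. What makes these models accessible is that their phases can be exchanged inside any region by relabeling spins.

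The hard-core model has no such relabeling. Dobrushin's argument uses a unit translation instead, which is an automorphism that also moves every vertex by one step. On a general Cayley graph these two properties come apart: left multiplications have the first, and right multiplications by generators have the second. One must then show directly that the even and odd partition functions of any finite region agree up to a boundary term. On nonamenable graphs this is routine, since volume and boundary are comparable. Much of the recent progress at low temperatures likewise concerns expanders and treelike graphs; see, e.g.,~\cite{KOT26,NP26,BGPZ26}.

Without expansion, the standard tool is Pirogov--Sinai theory~\cite{PS75,Zah84,BI89}. It was developed on $\mathbb Z^d$, where the boundary of a region without holes is connected. The closest work to ours is that of Cannon, Helmuth and Perkins~\cite{CHP24}, who carried the theory beyond lattices for the hard-core model. They proved coexistence on one-ended bipartite transitive graphs that satisfy an isoperimetric condition and have a bounded cycle basis. The last hypothesis is a form of finite presentability, and it is what keeps interfaces connected. It excludes, for instance, the lamplighter group, which is amenable and has minimal cuts consisting of pieces arbitrarily far apart~\cite{Tim07}.

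In this paper we remove all such hypotheses, leaving only the necessary condition $p_c<1$. Our starting point is the work of Blanca and Gheissari~\cite{BG23}, who met a similar obstruction when studying random-cluster dynamics on graphs with no dual. They observed that the giant component does not itself transmit disagreements. These travel along chains of finite pieces cut off from the giant, and such chains can be controlled by a percolation hypothesis. We show that an equilibrium form of this idea is strong enough to take the place of the cluster expansion.

\subsection{The hard-core model}

From now on, $G=(V,E)$ is infinite and connected, with maximum degree $\Delta$, and $B_R(v)$ is the ball of radius $R$ about $v$. The graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on $V$, and \emph{transitive} if it has one. It has \emph{superlinear growth} if $\limsup_R|B_R(v)|/R=\infty$. It is \emph{amenable} if $\inf|\partial_e\Lambda|/|\Lambda|=0$ over finite nonempty $\Lambda$, where $\partial_e\Lambda$ is the edge boundary. A measure is \emph{periodic} if it is invariant under some group of automorphisms with finitely many orbits.

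\begin{theorem}\label{thm:hard-core}
For every $\Delta$ there is $\lambda_0(\Delta)<\infty$ such that the following holds for the hard-core model on every bipartite transitive graph $G$ of degree $\Delta$.
\begin{enumerate}
\item If $G$ has superlinear growth and $\lambda\ge\lambda_0$, there are distinct extremal Gibbs measures $\mu^{\ev}$ and $\mu^{\od}$. Under each, every vertex of the corresponding parity is occupied with probability at least $3/4$.
\item If in addition $G$ is amenable, every periodic Gibbs measure is a mixture of these two.
\item If $G$ does not have superlinear growth, the Gibbs measure is unique for every $\lambda$.
\end{enumerate}
\end{theorem}

Thus the hard-core model on a bipartite transitive graph has a phase transition if and only if $p_c<1$. Item (3) is a standard one-dimensional argument, and the content lies in items (1) and (2). The bound on $\lambda_0$ does not deteriorate with the length of the cycles in a basis, so it also gives new information for the graphs treated in~\cite{CHP24}.

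\subsection{Models with finitely many ground states}

Theorem~\ref{thm:hard-core} follows from a general result that needs no symmetry between the phases. Fix a group $\Gamma$ of automorphisms of $G$ with finitely many orbits, and a finite set $S$ of spins.

\begin{definition}\label{def:model}
A \emph{model} consists of $\Gamma$-invariant reference configurations $g_1,\dots,g_m\in S^V$ and energies $h_v:S^V\to[0,\infty]$, $v\in V$. Here $h_v$ depends only on the spins in $B_1(v)$, and $h_{\gamma v}(\gamma\sigma)=h_v(\sigma)$ for $\gamma\in\Gamma$. A vertex $v$ is \emph{$a$-correct} in $\sigma$ if $\sigma=g_a$ on $B_1(v)$, and \emph{incorrect} if this holds for no label $a$. The model has \emph{Peierls constant} $\tau$ if:
\begin{enumerate}
\item for $a\ne b$ and every edge $\{u,v\}$, the configurations $g_a$ and $g_b$ differ somewhere in $B_1(u)\cap B_1(v)$;
\item $h_v(g_a)\le1$ for all $v$ and $a$, while $h_v(\sigma)\ge\tau$ whenever $v$ is incorrect in $\sigma$.
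\end{enumerate}
\end{definition}

By item (1), a correct vertex has only one label, and adjacent correct vertices have the same label. Item (2) is the local form of the Peierls condition, as in~\cite{HS78}, with $\tau$ playing the role of the inverse temperature. Longer-range interactions are covered by applying the definition to a power of $G$.

A Gibbs measure is a law on $S^V$ under which every $h_v$ is finite, and the conditional law on a finite set $\Lambda$, given the other spins, is proportional to $\exp(-\sum_{v:B_1(v)\cap\Lambda\ne\emptyset}h_v)$. A spin $s_*$ is \emph{safe} if changing spins to $s_*$ never turns a finite $h_v$ into an infinite one. Without hard constraints, every spin is safe.

The random walk on $G$ that crosses each edge at rate $1$ projects to an irreducible Markov chain on the orbits of $\Gamma$. For a $\Gamma$-invariant function $\varphi$ on $V$, let $\avg\varphi$ be its mean under the stationary law of this chain. Write $e_a(v)=h_v(g_a)$. A \emph{symmetry} of a model is an automorphism of $G$ normalizing $\Gamma$, combined with a permutation of $S$, that preserves the energies.

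\begin{theorem}\label{thm:main}
Let $G$ be quasi-transitive of superlinear growth, and fix $\Gamma$, $S$, $m$ and $\epsilon\in(0,1/4]$. There is $\tau_0<\infty$ such that every model with Peierls constant $\tau_0$ has free energies $f_1,\dots,f_m\in\mathbb R$ with the following properties. Call a label $a$ \emph{stable} if $f_a=\min_bf_b$.
\begin{enumerate}
\item We have $|f_a-\avg{e_a}|\le\epsilon$, and $f_a$ is continuous in the Boltzmann factors $e^{-h_v}$. If a symmetry maps $g_a$ to $g_b$, then $f_a=f_b$.
\item For each stable $a$ there is an extremal, $\Gamma$-invariant Gibbs measure $\mu^a$. Under it, each vertex is $a$-correct with probability at least $1-\epsilon$, and the vertices that are not $a$-correct form only finite components.
\item If $G$ is amenable and there is a safe spin, the periodic Gibbs measures are exactly the mixtures of the measures $\mu^a$ with $a$ stable.
\end{enumerate}
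\end{theorem}

On $\mathbb Z^d$, the construction of the phases is due to Pirogov and Sinai~\cite{PS75}, and the completeness in item (3) is due to Zahradn\'ik~\cite{Zah84}; see also~\cite[Chapter 7]{FV17}. We record three consequences.

\begin{cor}\label{cor:applications}
Let $G$ be quasi-transitive of superlinear growth.
\begin{enumerate}
\item Take a model with Peierls constant $\tau_0$ and $e_a\equiv0$ for all $a$. For every nonempty set of labels there is $t\in[0,1]^m$ such that, after adding $t_a$ to the energy of each $a$-correct vertex, exactly those labels are stable.
\item If $G$ is bipartite and $\lambda$ is large enough, there is $t\in[0,1]$ for which the hard-core model has several Gibbs measures when even vertices have fugacity $\lambda^{\deg v}e^{-t}$ and odd vertices have fugacity $\lambda^{\deg v}e^{-(1-t)}$.
\item If $G$ is amenable, then at all sufficiently low temperatures every periodic Gibbs measure of the ferromagnetic $q$-state Potts model is a mixture of the $q$ monochromatic phases.
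\end{enumerate}
\end{cor}

For $q=2$, Raoufi~\cite{Rao20} classified the automorphism-invariant Gibbs measures on amenable transitive graphs at all temperatures.

\begin{remark}
Amenability cannot be dropped from item (3) of Theorem~\ref{thm:main}, as the free Ising measure on a regular tree shows. We also do not recover everything that the cluster expansion gives on $\mathbb Z^d$. In particular, we do not prove analyticity of the free energy or smoothness of the coexistence sets.
\end{remark}

\subsection{Proof ideas}

\subsubsection{Why contours are unavailable}
The classical theory splits a configuration into connected contours, each of which can be erased separately. When boundaries are disconnected, a single piece of interface need not enclose anything, and the pieces can be grouped into closed surfaces in several ways. We work with regions instead. A \emph{cell} is a finite connected set without holes. In the phase $a$, the $a$-correct vertices play the part of the giant component, and the remaining vertices are covered by a canonical family of cells.

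This representation is exact, but it does not suit a cluster expansion. Cells exclude each other throughout their volume, while their probabilities are small only in terms of their boundary. Moreover, the weight of a cell includes the free energy of its interior and can be very large.

\subsubsection{Disagreement percolation through cells}
As in~\cite{BG23}, we trace the influence of a boundary along a chain of finite pieces, and bound the number of ways to continue the chain by the size of the current piece. This needs only a first moment of the volume of a cell. The required moment bound comes from $p_c<1$, through the estimate of Easo, Severo and Tassion~\cite{EST25} on the number of minimal cuts.

The chains in~\cite{BG23} are generated by a dynamics. Ours come from exchanging a cluster between two independent samples, a device of van den Berg~\cite{vdB93}; see~\cite{BuS95} for a related argument at low temperature. A first-moment condition for contour gases on $\mathbb Z^d$ appears in~\cite{FFG01}. Adding vertices in a random order, as in~\cite{Kie75,AP18}, then expresses the logarithm of a partition function as a bulk term plus a boundary error.

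\subsubsection{Comparing the phases}
The argument so far assumes that cells are unlikely. Following Zahradn\'ik~\cite{Zah84}, we enforce this by truncating their weights, and prove by induction that the truncation is inactive in a stable phase. To do so we cut the inside of a cell into smaller cells with pure boundary conditions. Only an upper bound is needed at this step, so it does no harm that a configuration can be cut up in more than one way. The same induction carries an exponential moment that yields completeness.

\section{Notation and preliminaries}\label{sec:prelim}

For finite $\Lambda\subset V$, let $\partial^-\Lambda$ and $\partial^+\Lambda$ be the sets of endpoints of $\partial_e\Lambda$ inside and outside $\Lambda$, respectively. Put $\Lambda^\circ=\Lambda\setminus\partial^-\Lambda$ and $\bar\Lambda=\Lambda\cup\partial^+\Lambda$. We use without comment that
\[
|\partial^\pm\Lambda|\le|\partial_e\Lambda|\le\Delta|\partial^-\Lambda|\,,\qquad |\partial_e(\Lambda^\circ)|\le\Delta|\partial^-\Lambda|\,.
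\]
For a function $\varphi$ on $V$, write $\varphi(\Lambda)=\sum_{v\in\Lambda}\varphi(v)$.

\subsection{Cells}

A finite set $\Lambda$ is \emph{full} if every component of $V\setminus\Lambda$ is infinite. The \emph{filling} $\hat\Lambda$ is obtained by adding to $\Lambda$ the finite components of $V\setminus\Lambda$. It is the smallest full set containing $\Lambda$, it is connected if $\Lambda$ is, and $\partial_e\hat\Lambda\subset\partial_e\Lambda$. If $\Lambda$ is full, so is $\Lambda^\circ$.

A \emph{cell} is a nonempty, connected, full set. Two cells are \emph{compatible} if they are at distance at least $2$. Sums over $A\ni v$ always range over cells.

\begin{lemma}\label{lem:laminar}
For finite $X\subset V$, let $\cD(X)$ consist of the maximal sets among the fillings of the components of $X$. Then $\cD(X)$ is a family of pairwise compatible cells covering $X$, and they lie in every full set that contains $X$. For $D\in\cD(X)$, the set $\partial^-D$ lies in a single component of $X$, and $\partial^+D\cap X=\emptyset$.
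\end{lemma}

\begin{proof}
Let $C,C'$ be distinct components of $X$. Each lies in one component of the complement of the other. If one of those two components is finite, the fillings are nested. Otherwise $\hat C$ avoids $C'$. Being connected, it then lies in the infinite component of $V\setminus C'$ that contains $C$, so $\hat C\cap\hat C'=\emptyset$. An edge between the two fillings would belong to both $\partial_eC$ and $\partial_eC'$ and would join $C$ to $C'$, which is impossible. The other claims follow from the properties of fillings listed above.
\end{proof}

All sums over families of cells will be handled by the following bound.

\begin{lemma}\label{lem:packing}
Let $\alpha\ge0$ and $u(A)\ge0$ satisfy $\alpha+\sum_{A\ni v}u(A)\le1$ for every $v$. Then for every finite $\Lambda$,
\[
\sum_{\cL}\alpha^{|\Lambda\setminus\bigcup\cL|}\prod_{A\in\cL}u(A)\le1\,,
\]
where $\cL$ ranges over the families of disjoint cells contained in $\Lambda$.
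\end{lemma}

\begin{proof}
Call the sum $\Sigma(\Lambda)$, so that $\Sigma(\emptyset)=1$. For $v\in\Lambda$ we have
\[
\Sigma(\Lambda)=\alpha\,\Sigma(\Lambda\setminus\{v\})+\sum_{v\in A\subset\Lambda}u(A)\,\Sigma(\Lambda\setminus A)\,,
\]
and the claim follows by induction on $|\Lambda|$.
\end{proof}

\subsection{Cells and edge-percolation}

We use the following known results. Here $\mathbb P_p$ denotes independent edge-percolation.

\begin{fact}\label{fact:geometry}
Let $G$ be quasi-transitive of superlinear growth.
\begin{enumerate}
\item We have $p_c<1$~\cite{DGRSY20}. If $G$ is transitive, then $p_c\le1-c$ for some $c=c(\Delta)>0$~\cite{HT21}.
\item If $G$ is transitive, $p=1-e^{-\beta}$ and $p_c=1-e^{-\beta_c}$, then $\mathbb P_p(v\leftrightarrow\infty)\ge1-\beta_c/\beta$~\cite{DT16}.
\item There is $C(G)$ such that $|A|\le C|\partial_eA|^2$ for all finite $A$. This is the isoperimetric inequality implied by at least quadratic growth~\cite{Tro85,CSC93}; see~\cite[Sections 4--5]{Woe00}.
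\item If $G$ is transitive, then $|A|\le(\diam(A)+1)|\partial^+A|$ for all finite $A$, with the diameter measured in $G$~\cite{BaS92}.
\end{enumerate}
\end{fact}

Superlinear growth enters the construction of phases only through the next lemma.

\begin{lemma}\label{lem:cell-sum}
Let $G$ be quasi-transitive of superlinear growth. For every $M>0$ there is $\kappa>0$ such that
\begin{equation}\label{eq:cell-sum}
\sum_{A\ni v}|A|\,e^{-\kappa|\partial_eA|}\le M\qquad\text{for all }v\in V\,.
\end{equation}
If $G$ is transitive, $\kappa$ depends only on $M$ and $\Delta$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:geometry}(1), there are $p<1$ and $\theta>0$ with $\mathbb P_p(u\leftrightarrow\infty)\ge\theta$ for all $u$. If $G$ is transitive, items (1)--(2) allow $p=1-c^2$ and $\theta=1/2$. We first show that
\begin{equation}\label{eq:EST}
\sum_{A\ni v}K^{-|\partial_eA|}\le1\,,\qquad\text{where}\quad K^{-1}=(1-p)\,(\theta/2)\,(p\theta/2)^{2/\theta}\,.
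\end{equation}
This is the theorem of~\cite{EST25}, whose argument we repeat to keep track of the constant.

Fix a cell $A\ni v$, let $L=\partial^-A$, and use only edges inside $A$. Every $u\in A$ is joined to $L$ with probability at least $\theta$. Start from $X=\{v\}$. As long as some $u\in A$ has $\mathbb P_p(u\leftrightarrow X)<\theta/2$, choose one that is adjacent to a vertex of $A$ without this property, and add it to $X$. By Harris's inequality, it is joined to the earlier members with probability at least $p\theta/2$.

With probability at least $\theta/2$, an added vertex is joined to $L$ but to no earlier member. The vertices for which this happens lie in distinct clusters meeting $L$. Taking expectations, at most $2|L|/\theta$ vertices are added. By Harris's inequality again, all of $L$ is joined to $v$ with probability at least $(p\theta/2)^{2|L|/\theta}(\theta/2)^{|L|}$. If moreover $\partial_eA$ is closed, the filling of the cluster of $v$ equals $A$. These events are disjoint for different $A$, which proves~\eqref{eq:EST}.

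Since $|\partial_eA|\ge1$, it remains to show that $|A|\le e^{C|\partial_eA|}$ for all cells. Fact~\ref{fact:geometry}(3) gives this with $C=C(G)$. For a uniform constant in the transitive case, let $k=|\partial_eA|$ and $r=\max_{u\in A}d(u,V\setminus A)$. For each $1\le j\le r$, some automorphic image of $A$ contains $v$ at distance exactly $j$ from its complement. These images are distinct, so $r\le K^k$ by~\eqref{eq:EST}. The connected set $A$ is covered by at most $k$ balls of radius $r$, whence $\diam(A)\le k(2r+1)$. Fact~\ref{fact:geometry}(4) now gives $|A|\le4k^2K^k$.
\end{proof}

\subsection{Averages of periodic functions}

\begin{lemma}\label{lem:average}
There is $C_\Gamma$ such that for every $\Gamma$-invariant $\varphi$ and every finite $\Lambda$,
\[
\big|\varphi(\Lambda)-\avg\varphi|\Lambda|\big|\le C_\Gamma\|\varphi\|_\infty|\partial_e\Lambda|\,.
\]
\end{lemma}

\begin{proof}
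The chain on orbits is finite and irreducible, so every invariant function of mean zero is in the range of its generator. Hence there is an invariant $u$ with $2\|u\|_\infty\le C_\Gamma\|\varphi\|_\infty$ and $\varphi(v)-\avg\varphi=\sum_{x\sim v}(u(x)-u(v))$. When we sum over $v\in\Lambda$, the edges inside $\Lambda$ cancel.
\end{proof}

For Sections~\ref{sec:disagreement}--\ref{sec:gibbs}, let $G,\Gamma,\epsilon$ be as in Theorem~\ref{thm:main}, and fix
\[
M=\frac{\epsilon}{2(\Delta+1)}\le\frac1{24}\,,\qquad \kappa\text{ as in~\eqref{eq:cell-sum}}\,,\qquad w(A)=e^{-\kappa|\partial_eA|}\,.
\]

\section{Disagreement percolation through cells}\label{sec:disagreement}

In this section we study a gas of cells without reference to spins. Given weights $z(A)\ge0$ and any finite $\Lambda$, not necessarily full, let
\[
\Xi(\Lambda)=\sum_\eta\prod_{A\in\eta}z(A)\,,
\]
where $\eta$ ranges over the families of pairwise compatible cells contained in $\Lambda$. Let $\mathbf P_\Lambda$ be the corresponding law of $\eta$, and $\mathbf E_\Lambda$ its expectation. We allow each cell of $\eta$ to carry an independent mark, whose law depends only on the cell.

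\begin{definition}\label{def:dilute}
The weights are \emph{dilute} if $z(A)\le w(A)\,\Xi(A)$ for every cell $A$.
\end{definition}

Dilute weights need not be small. They do, however, make cells unlikely.

\begin{lemma}\label{lem:joint}
For dilute weights and distinct cells $A_1,\dots,A_k$, we have $\mathbf P_\Lambda(A_1,\dots,A_k\in\eta)\le\prod_iw(A_i)$.
\end{lemma}

\begin{proof}
We may assume that the cells are compatible and contained in $\Lambda$. With $\Lambda'=\Lambda\setminus\bigcup_i\bar A_i$, the probability equals $\Xi(\Lambda')\prod_iz(A_i)/\Xi(\Lambda)$. Families in $\Lambda',A_1,\dots,A_k$ can be combined freely, so $\Xi(\Lambda)\ge\Xi(\Lambda')\prod_i\Xi(A_i)$.
\end{proof}

A \emph{chain} from $u$ to $v$ is a sequence of cells $A_1,\dots,A_k$ with $u\in A_1$ and $v\in A_k$, in which consecutive cells are incompatible. Let $T(u,v)$ be the sum of $\prod_iw(A_i)$ over all such chains. It is symmetric in $u$ and $v$. A cell incompatible with $A$ meets $\bar A$, and $|\bar A|\le(\Delta+1)|A|$. Summing over $A_k,A_{k-1},\dots,A_1$ in turn and using~\eqref{eq:cell-sum}, we get
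\begin{equation}\label{eq:chain-sum}
\sum_{v\in V}T(u,v)\le\sum_{k\ge1}M\big((\Delta+1)M\big)^{k-1}\le2M\,.
\end{equation}
The next proposition shows that a change of domain is felt only through chains.

\begin{proposition}\label{prop:disagreement}
Suppose the weights are dilute. Let $U\subset\Lambda$ and $\Lambda_1,\Lambda_2$ be finite sets with $\Lambda_1\cap\Lambda=\Lambda_2\cap\Lambda$. If $F$ takes values in $[0,1]$ and depends only on the marked cells that meet $U$, then
\[
\big|\mathbf E_{\Lambda_1}F-\mathbf E_{\Lambda_2}F\big|\le2\sum_{u\in U}\sum_{x\in\partial^+\Lambda}T(u,x)\,.
\]
\end{proposition}

\begin{proof}
Draw $\eta_1\sim\mathbf P_{\Lambda_1}$ and $\eta_2\sim\mathbf P_{\Lambda_2}$ independently. Form a bipartite graph by joining a cell of $\eta_1$ to a cell of $\eta_2$ when they are incompatible. Let $\cK$ be the union of the components that contain a cell meeting $U$.

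On the event that all cells of $\cK$ lie in $\Lambda$, move each of them, with its mark, to the other family. The new families are compatible and lie in $\Lambda_1$ and $\Lambda_2$, respectively. The operation preserves $\cK$ and the product of the weights, so it is a measure-preserving involution of this event. It exchanges $F(\eta_1)$ and $F(\eta_2)$. The difference of the expectations is therefore at most the probability that some cell of $\cK$ is not contained in $\Lambda$.

In that case, take a shortest path $A_1,\dots,A_k$ in the bipartite graph from a cell meeting $U$ to a cell not contained in $\Lambda$. The connected set $A_k$ meets both $\bar\Lambda$ and $V\setminus\Lambda$, so it meets $\partial^+\Lambda$. The path is thus a chain from $U$ to $\partial^+\Lambda$. It alternates between the families, and its cells from any one family are distinct. By independence and Lemma~\ref{lem:joint}, a given chain occurs in this way with probability at most $2\prod_iw(A_i)$. A union bound completes the proof.
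\end{proof}

We now deduce the estimate that would classically come from the cluster expansion.

\begin{proposition}\label{prop:surface}
For dilute weights there is a function $\psi:V\to[0,2M]$ such that
\begin{equation}\label{eq:surface}
\big|\log\Xi(\Lambda)-\psi(\Lambda)\big|\le|\partial_e\Lambda|\qquad\text{for every finite }\Lambda\,.
\end{equation}
The map $z\mapsto\psi$ commutes with automorphisms of $G$, and each $\psi(v)$ is continuous under pointwise convergence of dilute weights.
\end{proposition}

\begin{proof}
For finite $W\ni v$, let
\[
\ell(v,W)=\log\frac{\Xi(W)}{\Xi(W\setminus\{v\})}=-\log\mathbf P_W(v\text{ lies in no cell of }\eta)\,.
\]
By Lemma~\ref{lem:joint} and~\eqref{eq:cell-sum}, this probability is at least $1-M$, so $0\le\ell\le2M$. The logarithm is $2$-Lipschitz on $[1/2,1]$. Hence Proposition~\ref{prop:disagreement} gives, for finite $\Lambda\ni v$,
\begin{equation}\label{eq:ell}
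|\ell(v,W)-\ell(v,W\cap\Lambda)|\le4\sum_{x\in\partial^+\Lambda}T(v,x)\,.
\end{equation}
For $\Lambda=B_R(v)$, the right side tends to zero with $R$ by~\eqref{eq:chain-sum}. We may therefore define $\ell(v,W)=\lim_R\ell(v,W\cap B_R(v))$ for infinite $W$, and~\eqref{eq:ell} remains valid. The convergence is uniform over $W$ and over dilute weights.

Let $(t_u)_{u\in V}$ be independent uniform variables on $[0,1]$. Set $W_v=\{u:t_u\le t_v\}$ and $\psi(v)=\mathbb E\,\ell(v,W_v)$. Adding the vertices of $\Lambda$ in increasing order of $t_v$ gives $\log\Xi(\Lambda)=\sum_{v\in\Lambda}\ell(v,W_v\cap\Lambda)$ almost surely. Take expectations and use~\eqref{eq:ell}, the symmetry of $T$, and~\eqref{eq:chain-sum}:
\[
\big|\log\Xi(\Lambda)-\psi(\Lambda)\big|\le4\sum_{x\in\partial^+\Lambda}\sum_{v\in\Lambda}T(x,v)\le8M|\partial_e\Lambda|\,.
\]
This implies~\eqref{eq:surface}. The construction commutes with automorphisms. Finally, $\psi(v)$ is a uniform limit of continuous functions of finitely many weights.
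\end{proof}

\section{Free energies and the Peierls bound for stable phases}\label{sec:peierls}

We return to a model with Peierls constant $\tau$. We first write each of its phases as a gas of cells and define the free energies $f_a$. We then show that the gas is dilute whenever $a$ is stable.

\subsection{Droplets and truncated weights}

Write $H_\Lambda=\sum_{v\in\Lambda}h_v$. For full $\Lambda$, let $\Omega_a(\Lambda)$ be the set of configurations in which every vertex outside $\Lambda$ is $a$-correct. Equivalently, $\sigma=g_a$ off $\Lambda^\circ$. Let
\[
Z_a(\Lambda)=\sum_{\sigma\in\Omega_a(\Lambda)}e^{-H_\Lambda(\sigma)}\,,
\]
and let $\mu^a_\Lambda$ be the corresponding probability measure. It is the Gibbs distribution on $\Lambda^\circ$ with boundary condition $g_a$.

Let $X_a(\sigma)$ be the set of vertices that are not $a$-correct. The \emph{droplets} of $\sigma\in\Omega_a(\Lambda)$ are the cells in $\cD(X_a(\sigma))$. For a cell $A$, let $\Omega_a^*(A)\subset\Omega_a(A)$ consist of the configurations whose only droplet is $A$, and put
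\[
z_a(A)=e^{e_a(A)}\sum_{\sigma\in\Omega_a^*(A)}e^{-H_A(\sigma)}\,.
\]
Denote the partition function of these weights by $\Xi_a$.

\begin{lemma}\label{lem:droplets}
Let $\Lambda$ be full. For a droplet $A$ of $\sigma\in\Omega_a(\Lambda)$, let $\sigma_A$ equal $\sigma$ on $A$ and $g_a$ elsewhere. The map $\sigma\mapsto\{(A,\sigma_A)\}$ is a bijection onto the compatible families of cells in $\Lambda$ with marks $\sigma_A\in\Omega_a^*(A)$. Moreover $\sigma=\sigma_A$ on $B_1(v)$ for each $v\in\bar A$, and
\begin{equation}\label{eq:factorization}
e^{-H_\Lambda(\sigma)}=e^{-e_a(\Lambda)}\prod_Ae^{e_a(A)-H_A(\sigma_A)}\,.
\end{equation}
In particular, $Z_a(\Lambda)=e^{-e_a(\Lambda)}\,\Xi_a(\Lambda)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:laminar}, the droplets are compatible and lie in $\Lambda$, and all vertices outside them are $a$-correct. This includes $\partial^+A$, so $\sigma=g_a$ on $B_1(v)$ for $v\in\partial^+A$. It follows that $\sigma=\sigma_A$ on $B_1(v)$ for $v\in\bar A$, and that $X_a(\sigma_A)=X_a(\sigma)\cap A$. Hence $\sigma_A\in\Omega_a^*(A)$, and~\eqref{eq:factorization} holds.

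Conversely, given a marked compatible family, let $\sigma$ equal $\sigma_A$ on each $A$ and $g_a$ elsewhere. Since $\sigma_A=g_a$ off $A^\circ$, every vertex outside the cells is $a$-correct, and $X_a(\sigma)=\bigcup_AX_a(\sigma_A)$. No edge joins two sets in this union, so the droplets of $\sigma$ are the given cells.
\end{proof}

Define truncated weights by induction on $|A|$:
\[
\tilde z_a(A)=\min\big\{z_a(A),\ w(A)\,\tilde\Xi_a^-(A)\big\}\,.
\]
Here $\tilde\Xi_a^-(A)$ is the partition function, with weights $\tilde z_a$, of the compatible families of cells properly contained in $A$. Write $\tilde\Xi_a$ for the partition function of $\tilde z_a$. Then
\begin{equation}\label{eq:half}
\tilde\Xi_a^-(A)\le\tilde\Xi_a(A)=\tilde\Xi_a^-(A)+\tilde z_a(A)\le2\,\tilde\Xi_a^-(A)\,,
\end{equation}
so the truncated weights are dilute. They are also $\Gamma$-invariant. Let $\psi_a$ be given by Proposition~\ref{prop:surface}, and set
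\[
f_a=\avg{e_a-\psi_a}\in[-1,1]\,,\qquad f=\min_af_a\,,\qquad\delta_a=f_a-f\in[0,2]\,.
\]
Put $\tilde Z_a(\Lambda)=e^{-e_a(\Lambda)}\,\tilde\Xi_a(\Lambda)$ and $C_0=1+C_\Gamma$. Proposition~\ref{prop:surface} and Lemma~\ref{lem:average} give
\begin{equation}\label{eq:truncated}
\big|\log\tilde Z_a(\Lambda)+f_a|\Lambda|\big|\le C_0|\partial_e\Lambda|\qquad\text{for every finite }\Lambda\,.
\end{equation}

\subsection{Removing the truncation}

For use in Section~\ref{sec:gibbs}, we also keep track of the vertices that are not surrounded by a stable phase. Fix $R\ge0$.

\begin{definition}\label{def:shield}
An \emph{$a$-shield} of $\sigma$ is a finite set $U$ such that every vertex of $\partial^+U$ is $a$-correct. Let $N_\Lambda(\sigma)$ be the number of $v\in\Lambda$ for which there is no $a$-shield $U$ with $a$ stable and $B_R(v)\subset U\subset\Lambda$.
\end{definition}

The quantity $N_\Lambda$ depends only on which vertices of $\bar\Lambda$ are correct, and with which labels. For disjoint sets $\Lambda_i\subset\Lambda$,
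\begin{equation}\label{eq:subadditive}
N_\Lambda\le\sum_iN_{\Lambda_i}+\Big|\Lambda\setminus\bigcup_i\Lambda_i\Big|\,.
\end{equation}
Choose $s>0$ such that $s|B_R(v)|\le1$ for all $v$, and $s\le\delta_b/2$ for every unstable $b$. For full $\Lambda$, define
\[
Z_b^s(\Lambda)=\sum_{\sigma\in\Omega_b(\Lambda)}e^{-H_\Lambda(\sigma)+sN_\Lambda(\sigma)}\,,\qquad
Y(\Lambda)=\max_{\xi\in S^V}\ \sum_{\sigma=\xi\text{ off }\Lambda}e^{-H_{\Lambda^\circ}(\sigma)+sN_\Lambda(\sigma)}\,.
\]
The second sum has an arbitrary boundary condition and omits the energy of $\partial^-\Lambda$. Finally, set
\begin{gather}
C_1=C_0+1\,,\qquad C_2=\log(2|S|)+\Delta\log m+2(\Delta+1)+C_1\Delta^2+\kappa\Delta\,,\nonumber\\
\tau_0=C_2+\Delta(\kappa+C_0\Delta+2)\,.\label{eq:tau0}
\end{gather}
These constants do not depend on $R$, $s$ or the energies.

\begin{proposition}\label{prop:induction}
Suppose $\tau\ge\tau_0$. For every full $\Lambda$ and every label $b$:
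\begin{enumerate}
\item[(a)] $Y(\Lambda)\le\exp(-f|\Lambda|+C_2|\partial^-\Lambda|)$;
\item[(b)] if $\Lambda$ is a cell and $\delta_b|\Lambda|\le|\partial_e\Lambda|$, then $\tilde z_b(\Lambda)=z_b(\Lambda)$;
\item[(c)] $Z_b^s(\Lambda)\le\exp(-f|\Lambda|+C_1|\partial_e\Lambda|)$.
\end{enumerate}
In particular, for stable $b$ the weights $z_b=\tilde z_b$ are dilute.
\end{proposition}

\noindent\textbf{Proof strategy.} We induct on $|\Lambda|$. For (a), we cut a configuration into smaller cells with pure boundary conditions and apply (c) to each. A droplet has an incorrect boundary layer, so (a) bounds its weight and gives (b). For (c) in an unstable phase, the free energy lost outside the large droplets pays for the entropy of placing them.

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:induction}}}]
The claims are trivial for the empty set. Let $\Lambda\ne\emptyset$, and assume them for all smaller full sets.

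\smallskip
\emph{Proof of (a).} Fix $\xi$. Given $\sigma$, let $X$ be the set of correct vertices in $\Lambda^\circ$. Write $\cD(X)=\{D_1,\dots,D_k\}$ and $J=\Lambda\setminus\bigcup_iD_i$. Since $\Lambda^\circ$ is full, Lemma~\ref{lem:laminar} gives $D_i\subset\Lambda^\circ$. Hence $\partial^-\Lambda\subset J$, every vertex of $J\setminus\partial^-\Lambda$ is incorrect, and $\partial^+D_i\subset J$. The last inclusion yields
\begin{equation}\label{eq:J}
k\le\sum_i|\partial_eD_i|\le\Delta|J|\,,\quad
\Big|\Lambda\setminus\bigcup_iD_i^\circ\Big|\le(\Delta+1)|J|\,,\quad
\sum_i|\partial_e(D_i^\circ)|\le\Delta^2|J|\,.
\end{equation}
The set $\partial^-D_i$ lies in one component of $X$, so its vertices share a label $b_i$. Let $\sigma_i$ equal $\sigma$ on $D_i$ and $g_{b_i}$ elsewhere. Then $\sigma_i\in\Omega_{b_i}(D_i^\circ)$, and $\sigma_i=\sigma$ on $B_1(v)$ for each $v\in D_i$. Using $h_v\ge0$, $s\le1$ and~\eqref{eq:subadditive},
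\[
e^{-H_{\Lambda^\circ}(\sigma)+sN_\Lambda(\sigma)}\le e^{-\tau(|J|-|\partial^-\Lambda|)+(\Delta+1)|J|}\prod_ie^{-H_{D_i^\circ}(\sigma_i)+sN_{D_i^\circ}(\sigma_i)}\,.
\]

Fix the family $\{D_i\}$. The configuration $\sigma$ is determined by its spins on $J$ and by the pairs $(b_i,\sigma_i)$. We sum over all choices of these, including those that do not arise from any $\sigma$. There are at most $|S|^{|J|}m^{\Delta|J|}$ choices of spins on $J$ and labels. Each $D_i^\circ$ is full and smaller than $\Lambda$, so (c), \eqref{eq:J} and $|f|\le1$ give
\[
\prod_iZ^s_{b_i}(D_i^\circ)\le\exp\big(-f|\Lambda|+(\Delta+1)|J|+C_1\Delta^2|J|\big)\,.
\]
Also $e^{-\kappa\Delta|J|}\le\prod_iw(D_i)$. By the choice of $C_2$, the family contributes at most
\[
e^{-f|\Lambda|+\tau|\partial^-\Lambda|-(\tau-C_2)|J|}\ 2^{-|J|}\prod_iw(D_i)\ \le\ e^{-f|\Lambda|+C_2|\partial^-\Lambda|}\ 2^{-|J|}\prod_iw(D_i)\,,
\]
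where we used $|J|\ge|\partial^-\Lambda|$ and $\tau\ge C_2$. Summing over families with Lemma~\ref{lem:packing}, for $\alpha=1/2$ and $u=w$, proves (a).

\smallskip
\emph{Proof of (b).} Let $A\subset\Lambda$ be a cell, possibly $\Lambda$ itself, and let $\sigma\in\Omega_b^*(A)$. A vertex of $\partial^-A$ is not $b$-correct but has a $b$-correct neighbor. It is therefore incorrect, so $H_A(\sigma)\ge H_{A^\circ}(\sigma)+\tau|\partial^-A|$. By (a) and~\eqref{eq:tau0},
\begin{equation}\label{eq:droplet}
W_b(A):=\sum_{\sigma\in\Omega_b^*(A)}e^{-H_A(\sigma)+sN_A(\sigma)}\le e^{-\tau|\partial^-A|}\,Y(A)\le w(A)\,e^{-f|A|-(C_0\Delta+2)|\partial_eA|}\,.
\end{equation}
If $\delta_b|A|\le|\partial_eA|$, then~\eqref{eq:half} and~\eqref{eq:truncated} give
\[
e^{-e_b(A)}\,\tilde\Xi_b^-(A)\ge\tfrac12\,e^{-f_b|A|-C_0|\partial_eA|}\ge e^{-f|A|-(C_0+2)|\partial_eA|}\,.
\]
Since $e^{-e_b(A)}z_b(A)\le W_b(A)$, we obtain $z_b(A)\le w(A)\,\tilde\Xi_b^-(A)$. This proves (b).

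\smallskip
\emph{Proof of (c).} Suppose first that $b$ is stable. By (b), no cell in $\Lambda$ is truncated, so $Z_b(\Lambda)=\tilde Z_b(\Lambda)$. The set $\Lambda$ is a $b$-shield of every $\sigma\in\Omega_b(\Lambda)$. Thus $N_\Lambda$ counts only vertices within distance $R$ of $\partial^+\Lambda$, and $sN_\Lambda\le|\partial_e\Lambda|$. Now (c) follows from~\eqref{eq:truncated}.

Suppose next that $b$ is unstable. Call a cell $A$ \emph{large} if $\delta_b|A|>|\partial_eA|$. Fix the family $\cL$ of large droplets, and let
\[
Q=\Lambda\setminus\bigcup_{A\in\cL}A\,,\qquad Q'=\Lambda\setminus\bigcup_{A\in\cL}\bar A\,.
\]
The other droplets lie in $Q'$, and by (b) their weights are not truncated. By~\eqref{eq:factorization}, \eqref{eq:subadditive} and $e_b\ge0$, the configurations whose large droplets are $\cL$ contribute at most
\begin{equation}\label{eq:large}
e^{s|Q|}\,\tilde Z_b(Q')\prod_{A\in\cL}W_b(A)
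\end{equation}
to $Z_b^s(\Lambda)$. With $P=\sum_{A\in\cL}|\partial_eA|$, we have $|Q\setminus Q'|\le P$ and $|\partial_eQ'|\le|\partial_e\Lambda|+\Delta P$. So~\eqref{eq:truncated} gives
\[
\tilde Z_b(Q')\le\exp\big(-f_b|Q|+C_0|\partial_e\Lambda|+(C_0\Delta+1)P\big)\,.
\]
Together with~\eqref{eq:droplet} and $s\le\delta_b/2$, this bounds~\eqref{eq:large} by
\[
e^{-f|\Lambda|+C_0|\partial_e\Lambda|}\ e^{-\delta_b|Q|/2}\prod_{A\in\cL}w(A)\,.
\]
A large cell has $\delta_b|A|>1$. Hence, by~\eqref{eq:cell-sum} and $\delta_b\le2$,
\[
\sum_{A\ni v,\ A\text{ large}}w(A)\le\delta_bM\le\delta_b/4\le1-e^{-\delta_b/2}\,.
\]
We can therefore sum over $\cL$ by Lemma~\ref{lem:packing}, with $\alpha=e^{-\delta_b/2}$ and $u$ the restriction of $w$ to large cells. This proves (c).
\end{proof}

\section{Construction and classification of Gibbs measures}\label{sec:gibbs}

In this section we prove Theorem~\ref{thm:main}, assuming throughout that $\tau\ge\tau_0$. We use two standard facts~\cite[Chapter 7]{Geo11}: a Gibbs measure conditioned on a tail event is a Gibbs measure, and distinct extremal Gibbs measures are mutually singular.

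\subsection{The stable phases}

Let $\cE_a$ be the event that every finite set is contained in an $a$-shield. Changing finitely many spins does not affect $\cE_a$, so it is a tail event.

\begin{lemma}\label{lem:phases}
Let $a$ be stable. Along any sequence of full sets that eventually contains every vertex, $\mu^a_\Lambda$ converges to the same Gibbs measure $\mu^a$. This measure has the properties in item (2) of Theorem~\ref{thm:main}, and it is the only Gibbs measure giving $\cE_a$ probability one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:droplets} and Proposition~\ref{prop:induction}, the marked droplets under $\mu^a_\Lambda$ form a gas with dilute weights. The spins in a finite set $U$ are determined by the marked droplets meeting $U$. Fix a vertex $o$, and apply Proposition~\ref{prop:disagreement} to two full sets containing $B_r(o)$. By~\eqref{eq:chain-sum}, their marginals on $U$ differ by an amount tending to zero with $r$, uniformly in the two sets. This gives the limit $\mu^a$. It is $\Gamma$-invariant because it does not depend on the sequence, and it is a Gibbs measure because the energies have finite range.

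By Lemma~\ref{lem:joint}, the component of $v$ in $X_a(\sigma)$ has at least $k\ge1$ vertices with probability at most
\[
\sum_{A\ni v,\ |A|\ge k}w(A)\le M/k\,.
\]
This is a local event, so the bound passes to $\mu^a$. Thus $v$ is $a$-correct with probability at least $1-\epsilon$, and all components of $X_a(\sigma)$ are finite. Adding to a finite set $U$ the components that meet $\bar U$ produces an $a$-shield, so $\mu^a(\cE_a)=1$.

Now let $\nu$ be any Gibbs measure with $\nu(\cE_a)=1$, and take full sets $\Lambda_n\uparrow V$. Unions and fillings of $a$-shields are $a$-shields. So there is a largest $a$-shield $U_n\subset\Lambda_n$, and it is full. We have $U_n=U$ exactly when $U$ is an $a$-shield and no subset of $\Lambda_n$ properly containing $U$ is one. This event depends only on which vertices outside $U$ are $a$-correct, hence only on the spins off $U^\circ$. On it, $\sigma=g_a$ on $\partial^-U\cup\partial^+U$. Given $U_n=U$, the spins in $U$ therefore have the same law as under $\mu^a_U$. Since $U_n\uparrow V$ almost surely, the convergence proved above gives $\nu=\mu^a$.

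Finally, if $\mu^a$ is a nontrivial mixture of two Gibbs measures, both give $\cE_a$ probability one. Both then equal $\mu^a$, so $\mu^a$ is extremal.
\end{proof}

\subsection{Completeness on amenable graphs}

\begin{lemma}\label{lem:shielded}
Suppose $G$ is amenable and there is a safe spin. Under any periodic Gibbs measure $\mu$, almost surely $\cE_a$ holds for some stable $a$.
\end{lemma}

\begin{proof}
Fix $R$, and take $s$ as in Section~\ref{sec:peierls}. Below, $C$ may depend on everything except $\Lambda$ and the boundary condition. Let $\Lambda$ be full, and let $\xi$ be a configuration with all $h_v(\xi)$ finite. Given that $\sigma=\xi$ off $\Lambda^\circ$, the law of $\sigma$ is $e^{-H_\Lambda}/Z^\xi$ for a normalizing constant $Z^\xi$. We claim that
\begin{equation}\label{eq:lower}
Z^\xi\ge\exp\big(-f|\Lambda|-C|\partial_e\Lambda|\big)\,.
\end{equation}

Let $\Lambda_0=\Lambda$ and $\Lambda_{j+1}=\Lambda_j^\circ$. Take a stable $a$ and any $\sigma'\in\Omega_a(\Lambda_3)$ of finite energy. Let $\sigma$ equal $\xi$ off $\Lambda_1$, the safe spin on $\Lambda_1\setminus\Lambda_3$, and $\sigma'$ on $\Lambda_3$. No ball $B_1(v)$ meets both $V\setminus\Lambda_1$ and $\Lambda_3$. By safety, every $h_v(\sigma)$ is finite, and hence at most $C$. Moreover $h_v(\sigma)=h_v(\sigma')$ for $v\in\Lambda_4$. Therefore
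\[
Z^\xi\ge e^{-C|\Lambda\setminus\Lambda_4|}Z_a(\Lambda_3)\ge e^{-C|\Lambda\setminus\Lambda_4|}\tilde Z_a(\Lambda_3)\,.
\]
Both $|\Lambda\setminus\Lambda_4|$ and $|\partial_e\Lambda_3|$ are at most $C|\partial_e\Lambda|$, so~\eqref{eq:truncated} gives~\eqref{eq:lower}.

By~\eqref{eq:lower} and Proposition~\ref{prop:induction}(a), the conditional expectation of $e^{sN_\Lambda}$ is at most $Y(\Lambda)/Z^\xi\le e^{C|\partial_e\Lambda|}$. Jensen's inequality yields $\mu[N_\Lambda]\le C|\partial_e\Lambda|$. Let $\rho(v)$ be the probability that $B_R(v)$ lies in no shield with a stable label. Then
\[
\rho(\Lambda)\le\mu[N_\Lambda]\le C|\partial_e\Lambda|\qquad\text{for every full }\Lambda\,.
\]
Apply Lemma~\ref{lem:average} to a group with finitely many orbits that preserves $\mu$. It shows that the corresponding mean of $\rho$ is at most $C|\partial_e\Lambda|/|\Lambda|$. Filling a set does not increase this ratio, so by amenability the mean is zero. Every orbit has positive stationary mass, and hence $\rho\equiv0$.

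Thus, almost surely, every ball about a fixed vertex lies in a shield with a stable label. One of the finitely many labels occurs for arbitrarily large radii, and $\cE_a$ holds for that label.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Take $\tau_0$ from~\eqref{eq:tau0}. Since $0\le\psi_a\le2M\le\epsilon$, we have $|f_a-\avg{e_a}|\le\epsilon$. Each $z_a(A)$ is continuous in the Boltzmann factors. By induction so is $\tilde z_a(A)$, and by Proposition~\ref{prop:surface} so is $f_a$. A symmetry mapping $g_a$ to $g_b$ carries $z_a$, $\tilde z_a$, $\psi_a$ and $e_a$ to their counterparts for $b$. It also permutes the orbits of $\Gamma$ and preserves the chain on them, so it preserves $\avg{\cdot}$. Hence $f_a=f_b$, which completes item (1).

Item (2) is contained in Lemma~\ref{lem:phases}. For item (3), let $\mu$ be a periodic Gibbs measure. By Lemma~\ref{lem:shielded}, we can partition almost all configurations according to the least stable $a$ for which $\cE_a$ holds. The parts are tail events. By Lemma~\ref{lem:phases}, conditioning $\mu$ on a part of positive probability gives $\mu^a$. So $\mu$ is a mixture of stable phases. Conversely, every such mixture is a $\Gamma$-invariant Gibbs measure.
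\end{proof}

\section{Coexistence in the hard-core and Potts models}

It remains to put the examples in the form of Definition~\ref{def:model}. For bipartite $G$, let $\Gamma$ be the group of automorphisms preserving both parity classes. Let $g_{\ev}$ and $g_{\od}$ be the indicators of the two classes. Given $\tau>0$ and $\Gamma$-invariant numbers $t_v\in[0,1]$, set $h_v(\sigma)=\infty$ if $v$ and one of its neighbors are both occupied. Otherwise set
\begin{equation}\label{eq:hard-core-energy}
h_v(\sigma)=\tau\sum_{u\sim v}\big(1-\sigma(u)-\sigma(v)\big)+t_v\,\sigma(v)\,.
\end{equation}
In the total energy, the coefficient of $\sigma(v)$ is $t_v-2\tau\deg v$. This is therefore the hard-core model with fugacities $e^{2\tau\deg v-t_v}$.

The two reference configurations differ at every vertex. A vertex is correct exactly when each edge at it has one occupied endpoint, and otherwise $h_v\ge\tau$. So the model has Peierls constant $\tau$, and the spin $0$ is safe.

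\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:hard-core}}}]
Use~\eqref{eq:hard-core-energy} with $t_v=0$ and $\tau=(\log\lambda)/(2\Delta)$, and take $\epsilon=1/4$. The orbits of $\Gamma$ are the two parity classes, each of stationary mass $1/2$. Counting edges shows that the numbers of even and odd vertices in a finite $\Lambda$ differ by at most $|\partial_e\Lambda|/\Delta$, so we may take $C_\Gamma=1$. By Lemma~\ref{lem:cell-sum}, the constant $\tau_0$ in~\eqref{eq:tau0} then depends only on $\Delta$. Put $\lambda_0=e^{2\Delta\tau_0}$.

An automorphism taking an even vertex to an odd one exchanges the two classes. It is a symmetry of the model mapping $g_{\ev}$ to $g_{\od}$. Both labels are therefore stable, and items (1) and (2) follow from Theorem~\ref{thm:main}.

For item (3), fix a vertex $o$. Linear growth gives a constant $k$ and radii $R_n\to\infty$ with $|\partial^+B_{R_n}(o)|\le k$. Let $\nu_n$ be the measure~\eqref{eq:hard-core} on the subgraph induced by $B_{R_n}(o)$, and let $\nu$ be a subsequential limit. Under any Gibbs measure $\mu$, the set $\partial^+B_{R_n}(o)$ is vacant with probability at least $(1+\lambda)^{-k}$. Given this event, the spins in the ball have law $\nu_n$. Hence $\mu\ge(1+\lambda)^{-k}\nu$. No two Gibbs measures are then mutually singular, so there is only one.
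\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:applications}}}]
For item (1), let $\mathbf f(t)$ be the vector of free energies of the modified model. It is continuous in $t$, and $|f_a(t)-t_a|\le1/4$. Let $y_a=1/4$ for the prescribed labels and $y_a=3/4$ for the others. The map $t\mapsto y+t-\mathbf f(t)$ sends $[0,1]^m$ to itself. By Brouwer's theorem it has a fixed point, and there $\mathbf f(t)=y$.

For item (2), use~\eqref{eq:hard-core-energy} with $\tau=\frac12\log\lambda$, taking $t_v=t$ on even vertices and $t_v=1-t$ on odd vertices. Let $\pi_{\ev},\pi_{\od}>0$ be the stationary masses of the two classes, and choose $\epsilon$ less than half of each. Then $f_{\ev}-f_{\od}$ is within $2\epsilon$ of $t\pi_{\ev}-(1-t)\pi_{\od}$. It is negative at $t=0$ and positive at $t=1$, so by continuity both labels are stable for some $t$.

For item (3), at inverse temperature $\beta$ take $h_v(\sigma)=\frac\beta2\,|\{u\sim v:\sig(u)\ne\sigma(v)\}|$, with the $q$ constant configurations as references. This model has Peierls constant $\beta/2$. Permutations of the colors are symmetries, so all labels are stable, and Theorem~\ref{thm:main}(3) applies once $\beta\ge2\tau_0$.
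\end{proof}

\end{document}
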